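\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\vv}{\boldsymbol{v}}

\begin{document}

\title{Complete subgraphs of pseudo-random graphs and the solvability of
equations over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that there is an absolute constant $c>0$ such that, for every large
$t$, any set of $\gg\lambda(n/d)^{(1-c)t}$ vertices of an
$(n,d,\lambda)$-graph contains a copy of $K_t$. The exponent $t-1$ given by the
expander mixing lemma had been conjectured to be best possible. In particular,
optimally pseudo-random $K_t$-free graphs of density $\Theta(n^{-1/(2t-3)})$,
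which exist for $t=3,4$, do not exist for large $t$. We apply the result to
systems of norm, bilinear and quadratic equations over finite fields.
\end{abstract}

\section{Introduction}

The aim of this paper is to show that the usual spectral condition for a graph
to contain a complete subgraph is not optimal. We begin with the background to
this question. Throughout, $X\lesssim Y$ means that $X=O(Y)$, and $X\ll Y$ means
that $X=o(Y)$.

An $(n,d,\lambda)$-graph is a $d$-regular graph on $n$ vertices whose
eigenvalues, apart from the largest one, have absolute value at most $\lambda$.
By a theorem of Alon (\cite[Theorem 4.10]{ks}), a set $U$ of vertices of such a
graph contains a copy of $K_t$ as soon as
\begin{equation}\label{greedy}
|U|\gg\lambda(n/d)^{t-1}.
\end{equation}
Vinh (\cite{vinh}) used a colored form of this theorem to solve systems of norm,
bilinear and quadratic equations in large subsets of vector spaces over finite
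fields. He showed that the exponent $t/2$ suffices if one only asks for almost
all edge-colorings of $K_t$ (\cite[Theorem 2.7]{vinh}). For a prescribed
coloring, even a monochromatic one, the exponent remained $t-1$.

It has been conjectured that (\ref{greedy}) cannot be improved. An
$(n,d,\lambda)$-graph is \emph{optimally pseudo-random} if
$\lambda=O(\sqrt d)$. If such a graph is $K_t$-free, then (\ref{greedy}) gives
\begin{equation}\label{density}
d/n=O\big(n^{-1/(2t-3)}\big),
\end{equation}
and the conjecture is that (\ref{density}) is attained for every $t\ge3$. It
goes back to Sudakov, Szab\'o and Vu (\cite{ssv}) and to Krivelevich, Sudakov
and Szab\'o (\cite{kss}). Recent accounts are given by Conlon
(\cite[Section 3]{conlon}) and by Morris (\cite[Section 4]{morris}), who
describes it as widely believed. Alon (\cite{alon}) proved the case $t=3$, and
Han, Ihringer and Van Maldeghem (\cite{hiv}) recently proved the case $t=4$. For
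general $t$, Alon and Krivelevich (\cite{ak}) constructed examples of density
$\Theta(n^{-1/(t-2)})$, and Bishnoi, Ihringer and Pepe (\cite{bip}) improved
this to $\Theta(n^{-1/(t-1)})$. Ihringer (\cite{ihringer}) studied possible
examples under additional regularity assumptions. Mubayi and Verstra\"ete
(\cite{mv}) showed that the conjecture would determine the exponent of the
off-diagonal Ramsey numbers; Brada\v{c} (\cite{bradac}) has since found that
exponent by another route. To our knowledge, the exponents in (\ref{greedy}) and
(\ref{density}) have not previously been improved for any $t$.

We will show that the conjecture is false for all large $t$: the exponent $t-1$
in (\ref{greedy}) can be replaced by $(1-c)t$, where $c>0$ is an absolute
constant.

The following example explains the difficulty and guides the proof. Join two
points of a projective space over $\F_q$ if they are orthogonal with respect to
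a non-degenerate alternating form. If we build a clique by choosing random
vertices, then pseudo-randomness deteriorates as fast as the proof of
(\ref{greedy}) allows. To do better, one has to choose a vertex in the linear
span of the earlier ones, and such cliques are very rare. We prove that every
sufficiently pseudo-random graph in which the deterioration is this fast
contains ``dependent'' cliques of a similar kind.

Several of our tools are standard. We measure pseudo-randomness by four-cycles,
as in Chung, Graham and Wilson (\cite{cgw}). Section \ref{sec-flat} uses
conditioning to reduce correlations, as in Raghavendra and Tan (\cite{rt}).
Section \ref{sec-local} combines dependent random choice (see \cite{fs}) with a
Cauchy--Schwarz argument of the kind used with linear forms conditions (see
\cite{cfz}).

\section{Statement of results}

\subsection{Complete subgraphs in $(n,d,\lambda)$-graphs}

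Graphs are finite and simple unless stated otherwise. For sets $A,B$ of
vertices, let $e(A,B)$ be the number of adjacent pairs in $A\times B$. A graph
is \emph{$(p,\beta)$-jumbled} if
\[ \big|e(A,B)-p|A||B|\big|\le\beta\sqrt{|A||B|}\quad\text{for all }A,B. \]
This property passes to induced subgraphs. By the expander mixing lemma
(\cite[Corollary 9.2.5]{as}), an $(n,d,\lambda)$-graph is
$(d/n,\lambda)$-jumbled. Our main result is the following.

\begin{theorem}\label{main}
There are absolute constants $c,p_0>0$ and $t_0$ such that, for all $t\ge t_0$
and $0<p\le p_0$, every $(p,\beta)$-jumbled graph with at least
$\beta p^{-(1-c)t}$ vertices contains $K_t$.
\end{theorem}

Here $t$ may grow with the number of vertices. If $t$ is fixed, no restriction
on the density is needed.

\begin{corollary}\label{subsets}
For every $t\ge t_0$ there is a constant $\gamma_t$ such that any set of at
least $\gamma_t\lambda(n/d)^{(1-c)t}$ vertices of an $(n,d,\lambda)$-graph
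contains $K_t$.
\end{corollary}

\begin{corollary}\label{optimal}
For fixed $t\ge t_0$, every $K_t$-free $(n,d,\lambda)$-graph with
$\lambda=O(\sqrt d)$ satisfies
\[ d/n=O\big(n^{-1/(2(1-c)t-1)}\big). \]
If also $t>1/c$, this is smaller than (\ref{density}) by a power of $n$.
\end{corollary}

Our value of $c$ is extremely small, and we do not determine the best one. The
graphs of \cite{ak} show that it is at most $1/2$.

Theorem \ref{main} is obtained by iterating a statement about cliques of bounded
size. Given a graph and a real number $q\ge2$, which plays the role of $1/p$,
put $w(u,v)=q$ if $u,v$ are adjacent and $w(u,v)=0$ otherwise. Let $f=w-1$. For
a non-empty set $A$ of vertices, define
\[ C^A(u,v)=\E_{y\in A}f(u,y)f(v,y),\qquad S(A)=\E_{u,v\in A}C^A(u,v)^2 . \]
Thus $S(A)$ is a signed density of four-cycles in $A$. We write $N(X)$ for the
set of common neighbors of the vertices of $X$. The bound (\ref{greedy})
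corresponds to a loss of $q^2$ in $S$ for each vertex of the clique. The next
theorem saves one factor of $q$ within a bounded number of steps.

\begin{theorem}\label{local}
There are absolute constants $k_0,L,q_0$ with the following property. If
$q\ge q_0$ and $S(A)\le q^{-L}$, then there are a clique $X\subset A$ with
$1\le|X|\le k_0$ and a non-empty set $B\subset A\cap N(X)$ such that
\[ S(B)\le q^{2|X|-1}S(A). \]
\end{theorem}

\subsection{Systems of norm, bilinear and quadratic equations}

In this subsection $q$ is a large odd prime power.

\begin{theorem}\label{equations}
Fix $t\ge t_0$ and $d\ge2$, and let $a\in\F_q^*$. Each of the following systems,
in which $1\le i<j\le t$, has a solution in distinct elements $x_1,\dots,x_t$ of
$\mathcal E$.
\begin{enumerate}
\item $N_{\F_{q^d}/\F_q}(x_i+x_j)=a$, where $\mathcal E\subset\F_{q^d}$ and
$|\mathcal E|\gg q^{d/2+(1-c)t}$.
\item $B(x_i,x_j)=a$, where $B$ is a non-degenerate symmetric bilinear form,
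$\mathcal E\subset\F_q^d$ and $|\mathcal E|\gg q^{(d-1)/2+(1-c)t}$.
\item $Q(x_i-x_j)=a$, where $Q$ is a non-degenerate quadratic form,
$\mathcal E\subset\F_q^d$ and $|\mathcal E|\gg q^{(d-1)/2+(1-c)t}$.
\end{enumerate}
\end{theorem}

The corresponding results in \cite{vinh} have $t-1$ in place of $(1-c)t$. They
also allow different right-hand sides, which we do not treat. Theorem
\ref{equations} uses nothing but eigenvalues, and methods adapted to a
particular equation may give more.

\section{Properties of pseudo-random graphs}

\begin{lemma}\label{restrict}
If $\emptyset\ne B\subset A$, then
\[ |B|^4S(B)\le|A|^3\sum_{u\in B}\E_{v\in A}C^A(u,v)^2\le|A|^4S(A). \]
\end{lemma}

\begin{proof}
Let $F_A=(f(u,v))_{u,v\in A}$. The three quantities are
$\operatorname{tr}F_B^4$, $\sum_{u\in B}(F_A^4)_{uu}$ and
$\operatorname{tr}F_A^4$. Take an orthonormal eigenbasis $(e_i)$ of $F_B$,
extended by zero to $A$. By the spectral theorem and Jensen's inequality,
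$(e_i^TF_Ae_i)^4\le e_i^TF_A^4e_i$. Summing over $i$ gives the first
inequality, and the second is clear.
\end{proof}

We now fix the constants. Let $M=160$. By Ramsey's theorem, there is an integer
$K\ge6000$ such that every coloring of the pairs from $[K]=\{1,\dots,K\}$ with
$21M$ colors has a monochromatic set of size $M+1$. Put
\[ \eta=1/K,\qquad k=K^4,\qquad k_0=K+k+1. \]
The constants $L$ and $q_0$ are chosen last and are sufficiently large. Implied
constants, including the exponents in $q^{O(1)}$, do not depend on them.

\emph{From here to the end of Section \ref{sec-local}, we suppose that the
conclusion of Theorem \ref{local} fails for some $q\ge q_0$ and some $A$ with
$S(A)\le q^{-L}$.} Let $V$ be a non-empty subset of $A$ for which $S(V)$ is
minimal, and discard all other vertices. Put $n=|V|$, $\sigma=S(V)$ and $C=C^V$.
Then $0<\sigma\le q^{-L}$, and
\begin{equation}\label{H}
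S(B)>q^{2|X|-1}\sigma\quad\text{if $X$ is a clique, $1\le|X|\le k_0$ and
$\emptyset\ne B\subset N(X)$.}
\end{equation}
A single vertex has $S=1$, so $n\ge2$. By minimality and Lemma \ref{restrict}
with $B=V\setminus\{u\}$, we have
$(n-1)^4\sigma\le n^4\sigma-n^3\E_vC(u,v)^2$. Hence
\begin{equation}\label{row}
\E_vC(u,v)^2\le4\sigma\quad\text{for every }u\in V.
\end{equation}

Let $\mu$ be the uniform probability measure on $V$. Averages, norms and inner
products refer to $\mu$ unless stated otherwise. A quantity is
\emph{negligible} if its absolute value is at most $q^{O(1)}\sigma^{1/16}$. By
the choice of $L$, it is then smaller than any fixed power of $1/q$ that we
need. \emph{Almost all} means all but a proportion $o(1)$ as $q\to\infty$.

All tuples have bounded length. An $r$-clique is an ordered $r$-tuple of
pairwise adjacent vertices. Write $w_u=w(u,\cdot)$ and $f_u=f(u,\cdot)$. For
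$X=(x_1,\dots,x_r)\in V^r$, define
\[ h_X=\prod_{i=1}^rw_{x_i}=q^r1_{N(X)},\qquad
\Gamma(X)=\E h_X=q^r\mu(N(X)). \]
Thus $\Gamma(X)$ is the ratio of $|N(X)|$ to its expected size. We write
$\Gamma(X,Y)$ for the value on a concatenated tuple, and
$X_{<i}=(x_1,\dots,x_{i-1})$. Note that
\begin{equation}\label{step}
\Gamma(X,u)-\Gamma(X)=\langle f_u,h_X\rangle,\qquad\Gamma(X,u)\le q\Gamma(X),
\end{equation}
and that
\begin{equation}\label{telescope}
h_X-1=\sum_{i=1}^rh_{X_{<i}}f_{x_i}.
\end{equation}

\begin{lemma}\label{mixing}
For any function $g:V\to\mathbb R$ and any $\delta>0$,
\begin{align}
\E_{X\in V^r}\langle g,h_X-1\rangle^2&\le q^{O(1)}\sigma^{1/2}\|g\|_1\|g\|_2,
\label{variance}\\
\mu\{u:|\langle f_u,g\rangle|\ge\delta\}&\le4\sigma\|g\|_2^4\delta^{-4}.
\label{tail}
\end{align}
\end{lemma}

\begin{proof}
By (\ref{row}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{basic}
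\E_u\langle f_u,g\rangle^2=\E_{y,z}g(y)g(z)C(y,z)
\le2\sigma^{1/2}\|g\|_1\|g\|_2 .
\end{equation}
Applying this to each $gh_{X_{<i}}$ and using (\ref{telescope}), we get
(\ref{variance}). Let $U$ be the set in (\ref{tail}). Let $\phi(u)$ be the sign
of $\langle f_u,g\rangle$ for $u\in U$, and zero otherwise. By (\ref{basic}),
\[ \delta\mu(U)\le\E_yg(y)\langle f_y,\phi\rangle
\le\|g\|_2\big(2\sigma^{1/2}\mu(U)^{3/2}\big)^{1/2}, \]
which gives (\ref{tail}).
\end{proof}

\begin{lemma}\label{counting}
Let $Y$ be a clique, possibly empty, with $|\Gamma(Y)-1|\le1/q$. Then $N(Y)$
contains $(1+o(1))n^rq^{-\binom r2-r|Y|}$ $r$-cliques. If $X$ is a uniformly
random one, then its distribution is at most $q^{O(1)}\mu^r$, and for every
tuple $U$,
\begin{equation}\label{survive}
\Pr(X\subset N(U))\lesssim q^{-r|U|}\big(\Gamma(Y,U)^r+1\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $|g|\le q^{O(1)}$. In the average
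$\E_{X\in V^r}\prod_{i<j}w(x_i,x_j)\prod_ig(x_i)$, replace the factors
$w(x_i,x_j)$ by $1$, one at a time. With the other variables fixed, each error
has the form $\E f(x_i,x_j)g_1(x_i)g_2(x_j)$ with $|g_1|,|g_2|\le q^{O(1)}$, and
this is negligible by (\ref{basic}). So the average is $(\E g)^r$ plus a
negligible error. Taking $g=h_Y$ gives the first two assertions, and taking
$g=h_Yh_U$ then gives (\ref{survive}).
\end{proof}

By (\ref{variance}) with $g=1$, all but a negligible proportion of tuples $Y$
satisfy $|\Gamma(Y)-1|\le1/q$, and hence so do almost all cliques. By Lemma
\ref{counting}, a prescribed sub-tuple $Y$ of a uniformly random clique is
therefore within total variation distance $o(1)$ of a uniformly random clique of
its length. Given $Y$, the remaining vertices form a uniformly random clique in
$N(Y)$. We use these facts without further comment.

\section{Common neighborhoods}

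For $X\in V^r$, define $C_X(u,v)=\E\,h_Xf_uf_v$ and
\[ D_X=\E_{u,v}h_X(u)C_X(u,v)^2,\qquad S_X=\E_{u,v}h_X(u)h_X(v)C_X(u,v)^2 . \]
Then $S_X\le q^rD_X$, and $S_X=\Gamma(X)^4S(N(X))$ if $N(X)\neq\emptyset$.

\begin{definition}
A tuple $X\in V^r$ is \emph{typical} if $|\Gamma(X)-1|\le1/q$ and
$D_X\le25q^r\sigma$.
\end{definition}

The empty tuple is typical, and every typical $X\in V^r$ satisfies
\begin{equation}\label{typ}
S_X\lesssim q^{2r}\sigma,\qquad S(N(X))\lesssim q^{2r}\sigma .
\end{equation}

\begin{lemma}\label{typical}
All but a negligible proportion of the tuples in $V^r$ are typical. In
particular, almost all $r$-cliques are typical.
\end{lemma}

\begin{proof}
We have already dealt with the condition on $\Gamma(X)$. Write $h=h_X$.
Expanding the square in $D_X$ gives
\begin{equation}\label{dual}
D_X=\E_{y,z}h(y)h(z)C(y,z)C_X(y,z).
\end{equation}
Let $\theta=\sigma^{1/8}$ and $\phi=C^21_{|C|\le\theta}$, and put
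\[ E_1=\E_{y,z}h(y)h(z)|C||C_X-C|1_{|C|>\theta},\qquad
E_2=q^r\E_y|\langle\phi(y,\cdot),h-1\rangle|. \]
By (\ref{variance}), $\E_X|C_X(y,z)-C(y,z)|\le q^{O(1)}\sigma^{1/4}$ for all
$y,z$. Since $\E|C|1_{|C|>\theta}\le\sigma/\theta$, we get
$\E_XE_1\le q^{O(1)}\sigma^{9/8}$. By (\ref{row}),
$\|\phi(y,\cdot)\|_1\le4\sigma$ and
$\|\phi(y,\cdot)\|_2\le2\sigma^{1/2}\theta$, so (\ref{variance}) also gives
$\E_XE_2\le q^{O(1)}\sigma^{17/16}$. Thus, outside a negligible proportion of
tuples, $E_1,E_2\le\sigma$ and $\Gamma(X)\le2$.

For such $X$, by (\ref{row}), the pairs with $|C|>\theta$ contribute to
(\ref{dual}) at most
\[ \E_{y,z}h(y)h(z)C^2+E_1\le8q^r\sigma+\sigma. \]
The other pairs contribute at most
\[ \big(\E_{y,z}h(y)h(z)\phi\big)^{1/2}S_X^{1/2}
\le(8\sigma+E_2)^{1/2}(q^rD_X)^{1/2}. \]
Hence $D_X\le9q^r\sigma+3(q^r\sigma D_X)^{1/2}$, which implies
$D_X\le25q^r\sigma$.
\end{proof}

The following set will play the role of the linear span of a tuple.

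\begin{definition}
The \emph{closure} of a tuple $Z$ is
\[ T(Z)=\{u\in V:\Gamma(u)\le2,\ \Gamma(Z,u)\ge q^{1-\eta}\}. \]
\end{definition}

\begin{lemma}\label{closure}
For $1\le r\le K$, almost all $r$-cliques $Z$ satisfy $\mu(T(Z))\le q^r\sigma$.
\end{lemma}

\begin{proof}
By (\ref{step}) and (\ref{telescope}),
\[ \Gamma(Z,u)=\Gamma(Z)+\Gamma(u)-1+\sum_{i=1}^rC_{Z_{<i}}(z_i,u). \]
If $Z$ is typical and $u\in T(Z)$, then some term of the sum is at least $1$. So
$\mu(T(Z))\le\sum_i\E_uC_{Z_{<i}}(z_i,u)^2$. If $Z_{<i}$ is typical, the average
of the $i$-th term over $z_i\in N(Z_{<i})$ is
$D_{Z_{<i}}/\Gamma(Z_{<i})\le50q^{i-1}\sigma$. By Markov's inequality, this term
is at most $q^r\sigma/r$ for almost all cliques $(z_1,\dots,z_i)$, and the lemma
follows.
\end{proof}

\section{Twins}

We call $u,v$ \emph{twins over} $Y$ if $\Gamma(Y,u,v)\ge q^{1-\eta}$; the case
$u=v$ is allowed. In this section we deduce from (\ref{H}) that there are many
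twins. The first step is to show that $S$ grows slowly when a third moment is
small.

\begin{lemma}\label{slow}
Suppose that $S(U)\le2^{-8}$ and $\E_{u,v\in U}C^U(u,v)^3\le S(U)/q$. Then there
is $x\in U$ such that $U'=U\cap N(x)$ satisfies $|U'|\ge|U|/(2q)$ and
$S(U')\le256qS(U)$.
\end{lemma}

\begin{proof}
In this proof all averages are over $U$. Put $\rho(x)=\E w_x$,
$e(u,v,x)=\E f_uf_vf_x$ and
\[ \Sigma(x)=\E_{u,v}w_x(u)w_x(v)\big(C^U(u,v)+e(u,v,x)\big)^2 . \]
If $\rho(x)>0$, then $\Sigma(x)=\rho(x)^4S(U\cap N(x))$. Expanding the square
shows that $\E e^2=\E(C^U)^3$. Moreover,
\[ \E_xw_x(u)w_x(v)=C^U(u,v)+\rho(u)+\rho(v)-1\le C^U(u,v)+2q. \]
Therefore
\[ \E_x\Sigma(x)\le2\E(C^U)^3+4qS(U)+2q^2\E(C^U)^3\le8qS(U). \]
Since $\E(\rho-1)^2=\E C^U\le S(U)^{1/2}\le1/16$, at most a quarter of the
vertices have $\rho(x)<1/2$. So some $x$ has $\rho(x)\ge1/2$ and
$\Sigma(x)\le16qS(U)$, as required.
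\end{proof}

\begin{lemma}\label{twins}
Let $R=K+k-1$ and $0\le i\le K-1$. Almost all $R$-cliques $W$ have the following
property, where $Y$ consists of the first $i$ vertices of $W$. Every set
$B\subset N(W)$ with $|B|\ge q^{-1/8}|N(W)|$ contains more than
$2q^{i-19}\sigma n|B|$ ordered pairs of twins over $Y$.
\end{lemma}

\begin{proof}
Write $W=(Y,X)$ and $r=|X|=R-i\ge k$. Consider the weight
\[ \Phi(u,v)=h_W(u)h_W(v)\,|C_Y(u,v)|\,C_W(u,v)^2 . \]
We will show that $B\times B$ has large weight, and that the pairs which are not
twins have small weight.

Suppose that $W$ and $Y$ are typical, and let $B$ be as in the statement. By
Lemma \ref{restrict} and (\ref{typ}), $S(B)\lesssim q^{2R+1/2}\sigma$. If the
third moment hypothesis of Lemma \ref{slow} held both for $B$ and for the
resulting set $B'$, we would obtain a set $B''$ in the common neighborhood of an
$(R+2)$-clique with $S(B'')\lesssim q^{2R+5/2}\sigma$. This contradicts
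(\ref{H}). So, using (\ref{H}) again, there is $U\subset B$ with
$|U|\ge q^{-9/8}|N(W)|/2$ and
\[ \E_{u,v\in U}C^U(u,v)^3>S(U)/q>q^{2R-2}\sigma . \]
The function $g=1_U/\mu(U)$ satisfies $g\le q^2h_W\le q^{2+r}h_Y$, and
$C^U(u,v)=\E\,gf_uf_v$. Hence, in the positive semidefinite order,
\[ 0\preceq C^U\preceq q^2C_W,\qquad0\preceq C^U\preceq q^{2+r}C_Y . \]
By the Schur product theorem, $(C^U)^3\preceq q^{6+r}C_YC_W^2$, where products
are taken entrywise. Evaluating both quadratic forms at $g$, and using
$g\le q^2h_W1_B$, we obtain
$q^{2R-2}\sigma\le q^{10+r}\E\,\Phi1_{B\times B}$. That is,
\begin{equation}\label{weight}
\E\,\Phi1_{B\times B}\ge q^{R+i-12}\sigma .
\end{equation}

We next bound the contribution to $\E\Phi$ of the pairs that are not twins over
$Y$. This does not depend on $B$. Fix a typical $Y$, let $X$ be a random
$r$-clique in $N(Y)$, and let $\theta=\sigma^{1/8}$. The pairs with
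$|C_Y|\le\theta$ contribute at most $\theta S_W$, which is at most
$q^{O(1)}\sigma^{9/8}$ when $W$ is typical. For the other pairs, use
$C_W^2\le2(C_W-C_Y)^2+2C_Y^2$. We have
\[ C_W(u,v)-C_Y(u,v)=\langle h_Yf_uf_v,h_X-1\rangle . \]
So, by (\ref{variance}) and Lemma \ref{counting}, the expected contribution of
the first term is at most
$q^{O(1)}\sigma^{1/2}S_Y/\theta\le q^{O(1)}\sigma^{11/8}$. If $u,v$ are not
twins over $Y$, then $\E_Xh_X(u)h_X(v)\lesssim q^{(1-\eta)r}$ by
(\ref{survive}). Since $|C_Y|\le2q^2$, the expected contribution of the second
term is
\[ \lesssim q^{(1-\eta)r+2}S_Y\lesssim q^{R+i+2-\eta r}\sigma
\le q^{R+i-14}\sigma . \]
By Markov's inequality, for almost all $W$ the pairs that are not twins
contribute at most $q^{R+i-13}\sigma$.

For such $W$, twins account for at least half of the lower bound in
(\ref{weight}). Since $\Phi\le8q^{2R+6}$ and $|B|\le2q^{-R}n$, the number of
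ordered pairs of twins in $B$ is
$\gtrsim q^{i-R-18}\sigma n^2\gtrsim q^{i-18}\sigma n|B|$. The lemma follows.
\end{proof}

\section{A small set with many cliques}\label{sec-flat}

We now replace the vertices of a clique by their twins, one after another, as in
the exchange of bases of a vector space. A second clique is kept fixed, and it
will force the new vertices to stay in the closure of the original ones.

A \emph{state} is a $(K+k)$-clique $(Z,X)$, where $Z=(z_1,\dots,z_K)$. A
\emph{type} is a pair $(I,a)$ with $a\in I\subset[K]$. Write
$Z_I=(z_i)_{i\in I}$. A \emph{move} of type $(I,a)$ replaces $z_a$ by a vertex
of $T(Z_I)$.

\begin{lemma}\label{core}
There is a set $\mathcal C$, containing almost all states, with the following
property. For every $(Z,X)\in\mathcal C$ and every type $(I,a)$, we have
$\mu(T(Z_I))\le q^{|I|}\sigma$, and at least $q^{|I|-20}\sigma n$ moves of type
$(I,a)$ lead from $(Z,X)$ to a state in $\mathcal C$.
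\end{lemma}

\begin{proof}
Start with the states in which every vertex $u$ has $\Gamma(u)\le2$ and, for
every type $(I,a)$, the conclusion of Lemma \ref{closure} holds for $Z_I$ and
that of Lemma \ref{twins} holds for $W=(Z_{[K]\setminus\{a\}},X)$ and
$Y=Z_{I\setminus\{a\}}$. These are almost all states. As long as some remaining
state has too few moves of some type to remaining states, delete it and charge
it to that type.

Fix $(I,a)$ and $W$. Let $B$ be the set of vertices which, when inserted into
$W$ at position $a$, give a state charged to $(I,a)$. Suppose that $u,v\in B$
are twins over $Y$ and that the state of $u$ was deleted no later than that of
$v$. Then replacing $u$ by $v$ was an available move at the time of that
deletion. So $B$ contains at most $2q^{|I|-20}\sigma n|B|$ ordered pairs of
twins, and Lemma \ref{twins} gives $|B|\le q^{-1/8}|N(W)|$. Summing over $W$ and
over the types, we see that a proportion $O(q^{-1/8})$ of all states is deleted.
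\end{proof}

\begin{lemma}\label{flat}
There are a set $T\subset V$ and a probability measure $\nu$ on $T$ with the
following properties.
\begin{enumerate}
\item[(a)] $\mu(T)\le q^K\sigma$, and $\Gamma(u)\le2$ for all $u\in T$.
\item[(b)] $\nu\le2q^{20-K}\sigma^{-1}\mu$.
\item[(c)] Call $\vv\in V^M$ \emph{rich} if it is a clique and
$\mu(T(\vv)\cap T)\ge q^{M-20}\sigma/2$. Then
$\nu^M\{\vv\text{ is rich}\}\gtrsim1/q$.
\item[(d)] For $0\le s\le M$, let $\mathcal B_s$ be the set of $\vv\in V^s$ that
satisfy $\Gamma(\vv)\le2$ and are not typical. Then
$\nu^s(\mathcal B_s)\le q^{-4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: choice of a state.} Let $\tau=((I_1,a_1),\dots,(I_l,a_l))$ be a
sequence of types, with $1\le l\le K+1$. Given $Z^0=Z$ and vertices
$u_1,\dots,u_l$, let $Z^i$ be obtained from $Z^{i-1}$ by putting $u_i$ in
position $a_i$. We call $(u_1,\dots,u_l)$ a \emph{$\tau$-path} from $Z$ if, for
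every $i$, the set $T(Z^{i-1}_{I_i})$ contains $u_i$ and has measure at most
$q^K\sigma$. We claim that almost all states $(Z,X)$ satisfy
\begin{align}
\#\{\tau\text{-paths from $Z$ with }u_l\in N(X)\setminus T(Z)\}
&\le q^{-1}(q^{-20}\sigma n)^l,\label{paths}\\
\mu^s\big(\mathcal B_s\cap(T(Z)\cap N(X))^s\big)&\le q^{-4}\sigma^s\label{bad}
\end{align}
for all such $\tau$ and all $1\le s\le M$.

For (\ref{paths}), fix a typical $Z$. There are at most $(q^K\sigma n)^l$
$\tau$-paths, and they do not depend on $X$. Every path has $\Gamma(u_l)\le2$.
So if $u_l\notin T(Z)$, then $\Gamma(Z,u_l)<q^{1-\eta}$, and
$\Pr(u_l\in N(X))\lesssim q^{-\eta k}$ by (\ref{survive}). Since
$\eta k\ge(K+20)(K+1)+2$, Markov's inequality gives (\ref{paths}).

For (\ref{bad}), first consider the tuples $\vv$ with
$\Gamma(\vv,Z)<q^{s-1/2}$. Fix a typical $Z$ with $\mu(T(Z))\le q^K\sigma$. By
(\ref{survive}), the expected contribution of these tuples is
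$\lesssim(q^K\sigma)^sq^{-k/2}\le q^{-5}\sigma^s$.

For the remaining tuples, fix $\vv\in\mathcal B_s$ and append independent
uniform vertices $z_1,\dots,z_K$, one at a time. By (\ref{step}) and
(\ref{tail}), each step increases $\Gamma$ by at least $1$ with conditional
probability at most $q^{O(1)}\sigma$. If this happens $e$ times, then
$\Gamma(\vv,Z)\le(K+2)q^e$ by (\ref{step}). So the event
$\Gamma(\vv,Z)\ge q^{s-1/2}$ requires $e\ge s$, and has probability at most
$q^{O(1)}\sigma^s$. By Lemma \ref{counting}, the same holds when $Z$ is a random
clique. Since $\mu^s(\mathcal B_s)$ is negligible by Lemma \ref{typical}, the
expected contribution of these tuples is also at most $q^{-5}\sigma^s$. Markov's
inequality proves the claim.

Fix $(Z,X)\in\mathcal C$ satisfying (\ref{paths}) and (\ref{bad}), and put
$T=T(Z)$. Then (a) holds.

\emph{Step 2: a random walk.} Given $\tau$, start at $(Z,X)$ and make moves of
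the prescribed types, each chosen uniformly among the moves that stay in
$\mathcal C$. Every outcome is a $\tau$-path inside $N(X)$ and has probability
at most $(q^{-20}\sigma n)^{-l}$. By (\ref{paths}),
\begin{equation}\label{stay}
\Pr(u_l\notin T)\le1/q.
\end{equation}

Use the types $([K],1),\dots,([K],K)$. The outcome is a clique
$(v_1,\dots,v_K)$. Call it \emph{good} if all its vertices lie in $T$ and all
its sub-tuples of length $M$ are rich. If $|I|=M$ and $(v_i)_{i\in I}$ is not
rich, then a further move of type $(I,\min I)$ chooses a vertex outside $T$ with
probability at least $1/2$. So (\ref{stay}) shows that the outcome is good with
probability $1-O(1/q)$.

Call a complete outcome \emph{safe} if it is good. Working backwards, call a
partial outcome safe if at least half of its one-step continuations are safe.
The empty outcome is safe, since otherwise the walk would fail to be good with
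probability at least $2^{-K}$. From now on, choose each $v_l$ uniformly among
the safe continuations. The outcome is then always good, and for every vertex
$u$,
\begin{equation}\label{atoms}
\Pr(v_l=u\mid v_1,\dots,v_{l-1})\le2q^{20-K}/(\sigma n).
\end{equation}

\emph{Step 3: conditioning.} Let $\mathrm H$ denote Shannon entropy, and put
\[ H(i,l)=\mathrm H(v_l\mid v_1,\dots,v_i),\qquad1\le i<l\le K. \]
By (\ref{atoms}) and (a), these numbers lie between
$\log(q^{K-20}\sigma n/2)$ and $\log(q^K\sigma n)$. Divide this range into $21M$
intervals of length at most $(\log q)/M$. By the choice of $K$, there are
$l_0<l_1<\dots<l_M$ such that all $H(l_a,l_b)$ with $a<b$ lie in the same
interval. Let $P=(v_1,\dots,v_{l_0})$. By the chain rule, and since conditioning
does not increase entropy,
\[ \mathrm H(v_{l_1},\dots,v_{l_M}\mid P)\ge\sum_{a=1}^MH(l_{a-1},l_a)
\ge\sum_{a=1}^M\mathrm H(v_{l_a}\mid P)-\log q . \]
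Hence, for some value of $P$, the conditional distribution $J$ of
$(v_{l_1},\dots,v_{l_M})$ and the product $J'=\nu_1\times\dots\times\nu_M$ of
its marginals satisfy $\E_J\log(J/J')\le\log q$. By Jensen's inequality,
$J'(\operatorname{supp}J)=\E_J(J'/J)\ge1/q$.

Put $\nu=(\nu_1+\dots+\nu_M)/M$. Every tuple in $\operatorname{supp}J$ is rich
and $\nu^M\ge M^{-M}J'$, which gives (c). Property (b) follows from
(\ref{atoms}). Finally, $\nu$ is supported on $T\cap N(X)$ and
$\nu\le\sigma^{-1}\mu$. So (d) follows from (\ref{bad}) and the fact that
$\mathcal B_0$ is empty.
\end{proof}

\section{Dependent cliques - Proof of Theorem \ref{local}}\label{sec-local}

Let $T$ and $\nu$ be as in Lemma \ref{flat}. We restrict $\nu$ to the common
neighborhood of $j=K-132$ random vertices, and count the surviving $M$-cliques
in two ways.

Put $\delta=q^{-20}$. An index $i$ is a \emph{jump} of a tuple $\vv$ if
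\[ |\Gamma(\vv_{<i},v_i)-\Gamma(\vv_{<i})|\ge\delta, \]
and $\vv$ is \emph{regular} if it has no jump. A regular tuple has
$\Gamma(\vv)=1+O(\delta)$. By (\ref{step}), a tuple with $e$ jumps has
$\Gamma(\vv)\lesssim q^e$. Suppose that $v_i$ is chosen according to $\nu$. Since
$\|h_{\vv_{<i}}\|_2\le q^{i-1}$, it follows from (\ref{step}), (\ref{tail}) and
Lemma \ref{flat}(b) that
\begin{equation}\label{jump}
\Pr(i\text{ is a jump}\mid\vv_{<i})\le8q^{96+4i-K}.
\end{equation}
For $i\le4$ this is at most $8\delta q^{-j}$. Therefore
\begin{equation}\label{forms}
\E_{\vv\sim\nu^s}|\Gamma(\vv)^j-1|
\lesssim\delta+\sum_{e=1}^s(\delta q^{-j})^eq^{ej}\lesssim\delta
\qquad(s\le4).
\end{equation}
Note also that, for every tuple $\vv$,
\begin{equation}\label{swap}
\E_{X\in V^j}\prod_ih_X(v_i)=\Gamma(\vv)^j .
\end{equation}
Let $\chi(\vv)$ be $1$ if $\vv$ is a clique and $0$ otherwise, and let
$\pi=\E_{\nu^M}\chi$.

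\begin{lemma}\label{sample}
There is a set $\mathcal X\subset V^j$ with $\mu^j(\mathcal X)=1-O(q^{-4})$ such
that every $X\in\mathcal X$ satisfies
\begin{enumerate}
\item[(i)] $\mu(T\cap N(X))\le q^{136}\sigma$,
\item[(ii)] $\E_\nu h_X\le2$,
\item[(iii)] $\E_{\vv\sim\nu^M}\chi(\vv)\prod_{i=1}^Mh_X(v_i)=\pi+O(q^{-4})$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{flat}(a),
$\E_X\mu(T\cap N(X))\le(2/q)^jq^K\sigma\lesssim q^{132}\sigma$. By (\ref{forms})
and (\ref{swap}), $\E_X(\E_\nu h_X-1)^2\lesssim\delta$. So (i) and (ii) fail
with probability $O(q^{-4})$.

In the rest of the proof, $u,u',v$ are independent with distribution $\nu$, and
$h=h_X$. Define
\[ b_0(u,u')=\E_v\chi(u,v)\chi(u',v),\qquad
b_1(u,u')=\E_vh(v)\chi(u,v)\chi(u',v), \]
and
\begin{align*}
Q_0&=\E_{u,u'}(h(u)-1)(h(u')-1)\,b_0^{M-1},\\
Q_1&=\E_{u,u'}(h(u)+1)(h(u')+1)(b_1-b_0)^2 .
\end{align*}
Both $Q_0$ and $Q_1$ are non-negative, the first by the Schur product theorem.
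After expanding the square in $Q_1$, each is an average, over at most four
vertices, of a bounded function independent of $X$ times a product of factors
$h\pm1$. There is one factor for each vertex, and at least one factor is $h-1$.
Multiply out these factors and apply (\ref{swap}) and (\ref{forms}). The main
terms cancel, so $\E_XQ_0$ and $\E_XQ_1$ are $O(\delta)$. Thus
$Q_0,Q_1\le q^{-16}$ with probability $1-O(q^{-4})$.

Assume this and (ii). The difference between the left side of (iii) and $\pi$ is
$\sum_{s=1}^M\Delta_s$, where
\[ \Delta_s=\E_{\vv\sim\nu^M}\chi(\vv)\,h(v_1)\cdots h(v_{s-1})(h(v_s)-1). \]
Apply the Cauchy--Schwarz inequality in the variables other than $v_s$, with the
weight $h(v_1)\cdots h(v_{s-1})$. This gives
\[ \Delta_s^2\le2^M\E_{u,u'}(h(u)-1)(h(u')-1)\,b_1^{s-1}b_0^{M-s}. \]
Since $0\le b_0,b_1\le2$, we have
$|b_1^{s-1}b_0^{M-s}-b_0^{M-1}|\lesssim|b_1-b_0|$. By the Cauchy--Schwarz
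inequality again, $\Delta_s^2\lesssim Q_0+Q_1^{1/2}\lesssim q^{-8}$. This proves
(iii).
\end{proof}

We can now finish the proof of Theorem \ref{local}. For a tuple $\vv$, put
\[ m(\vv)=\E_{X\in V^j}1_{\mathcal X}(X)\prod_ih_X(v_i). \]
Then $m(\vv)\le\Gamma(\vv)^j$ by (\ref{swap}), and
$\E_{u\sim\nu}m(\vv,u)\le2m(\vv)$ by Lemma \ref{sample}(ii). By Lemma
\ref{sample}(iii),
\begin{equation}\label{lower}
\E_{\nu^M}\chi m\ge\pi-O(q^{-4}).
\end{equation}
We now bound the same average from above.

\emph{Cliques that are not regular.} Consider the cliques whose first jump is
$s$. Averaging out $v_{s+1},\dots,v_M$ costs a factor of at most $2^M$, so it is
enough to consider $s$-cliques $\vv$ whose only jump is $s$. If $\vv_{<s}$ is
not typical, then it lies in $\mathcal B_{s-1}$. Averaging out $v_s$ as well and
using Lemma \ref{flat}(d), we see that these cliques contribute $O(q^{-4})$.

If $\vv_{<s}$ is typical, then $\Gamma(\vv)<q^{7/8}$. Indeed, otherwise
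$|N(\vv)|\ge q^{-1/8}|N(\vv_{<s})|/2$, so Lemma \ref{restrict} and (\ref{typ})
give
\[ S(N(\vv))\lesssim q^{1/2}q^{2s-2}\sigma, \]
contrary to (\ref{H}). By (\ref{jump}), these cliques contribute
\[ \lesssim q^{96+4M-K}q^{7j/8}\le q^{736-K/8}\le q^{-4}. \]

\emph{Regular cliques.} These satisfy $m(\vv)\le1+O(\delta)$. Suppose that $\vv$
is both regular and rich, and choose $X$ uniformly from $N(\vv)^j$. Then
$m(\vv)=\Gamma(\vv)^j\Pr(X\in\mathcal X)$. Each $u\in T(\vv)\cap T$ lies in
$N(X)$ with probability
\[ \left(\frac{\Gamma(\vv,u)}{q\,\Gamma(\vv)}\right)^j
\ge2^{-j}q^{-\eta j}\ge2\alpha,\qquad\text{where }\alpha=2^{-j-1}q^{-1}. \]
So, with probability at least $\alpha$, the set $N(X)$ contains a proportion at
least $\alpha$ of $T(\vv)\cap T$. In that case
\[ \mu(T\cap N(X))\ge\alpha q^{M-20}\sigma/2\gtrsim q^{139}\sigma, \]
and $X\notin\mathcal X$ by Lemma \ref{sample}(i). Hence
$m(\vv)\le1-\alpha+O(\delta)$. By Lemma \ref{flat}(c) and (\ref{jump}), the
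regular rich cliques have $\nu^M$-measure $\gtrsim1/q$.

Adding up the contributions, we find an absolute constant $c'>0$ such that
\[ \E_{\nu^M}\chi m\le\pi-c'q^{-2}+O(q^{-4}). \]
This contradicts (\ref{lower}) for large $q$, and Theorem \ref{local} is proved.
\qed

\section{Complete subgraphs - Proofs of Theorem \ref{main} and its corollaries}

Let $c=1/(4k_0)$ and $q=1/p$, where $p_0$ is small enough. Let $G$ be a
$(p,\beta)$-jumbled graph with vertex set $V$, where $|V|\ge\beta q^{(1-c)t}$,
and let $\mu$ be the uniform probability measure on $V$. Put
$\varepsilon=q^{1-(1-c)t}$. For all $A,B\subset V$,
\[ |\E_{v,y}1_A(v)1_B(y)f(v,y)|\le\frac{q\beta}{|V|}\sqrt{\mu(A)\mu(B)}
\le\varepsilon\sqrt{\mu(A)}. \]
Since $f(u,\cdot)=q1_{N(u)}-1$, it follows that
$|\E_v1_A(v)C^V(u,v)|\le2q\varepsilon\sqrt{\mu(A)}$ for every $u$. Taking for
$A$ the sets on which $C^V(u,\cdot)>x$ and $C^V(u,\cdot)<-x$, we get
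\[ \mu\{v:|C^V(u,v)|>x\}\le8q^2\varepsilon^2/x^2\qquad(x>0). \]
As $|C^V|\le q^2$ and $q$ is large,
\begin{equation}\label{start}
S(V)\le\varepsilon^2+\int_\varepsilon^{q^2}\frac{16q^2\varepsilon^2}{x}\,dx
\le tq^3\varepsilon^2=tq^{5-2(1-c)t}.
\end{equation}

Start with $A=V$. As long as $S(A)\le q^{-L}$, apply Theorem \ref{local}, record
the clique $X$, and replace $A$ by $B$. The sets decrease strictly, so the
process stops. The recorded cliques together form a clique, say of size $s$.
Since $2|X|-1\le(2-4c)|X|$ at each step, the final set $A$ satisfies
\[ q^{-L}<S(A)\le q^{(2-4c)s}S(V). \]
If $s<t$, then (\ref{start}) gives $q^{2ct-L-5}<t$. This is false for all
$q\ge2$ and $t\ge t_0$, if $t_0$ is a large enough absolute constant. Theorem
\ref{main} follows. \qed

\medskip
For Corollary \ref{subsets}, put $p=d/n$ and $\gamma_t=(2/p_0)^t$. If
$p\le p_0$, apply Theorem \ref{main} to the induced subgraph. Suppose that
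$p>p_0$. By jumbledness, any set $U$ with $|U|\ge2\lambda/p$ contains a vertex
with at least $p|U|/2$ neighbors in $U$. Repeating this $t-1$ times, we find
$K_t$ in any set of at least $\lambda(2/p)^{t-1}$ vertices, and this number is
at most $\gamma_t\lambda$.

For Corollary \ref{optimal}, apply Corollary \ref{subsets} to the whole vertex
set. It gives $n\lesssim\sqrt{pn}\,p^{-(1-c)t}$, that is,
$p^{2(1-c)t-1}\lesssim1/n$. \qed

\section{Norm, product and Euclidean graphs - Proof of Theorem \ref{equations}}

In each case, join two elements if they satisfy the given equation, allowing
loops. The vertex sets are $\F_{q^d}$, $\F_q^d\setminus\{0\}$ and $\F_q^d$,
respectively. These graphs are regular of density $p=(1+o(1))/q$, and their
non-trivial eigenvalues are bounded in absolute value by
\[ \lambda=q^{d/2},\qquad\lambda=\sqrt{2q^{d-1}},\qquad\lambda=2q^{(d-1)/2}, \]
respectively (see \cite[Lemmas 7.1 and 8.1, Theorem 10.1]{vinh} and the
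references there). Deleting the loops changes $e(A,B)$ by at most
$|A\cap B|\le\sqrt{|A||B|}$, so the resulting simple graphs are
$(p,\lambda+1)$-jumbled. Theorem \ref{main}, applied to the subgraph induced by
the vertices in $\mathcal E$, gives a copy of $K_t$. Its vertices form the
required solution. \qed

\end{document}
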